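\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\allowdisplaybreaks

\begin{document}

\title{Finite-time blow-up for the classical Boussinesq (Amick--Schonbek) system in the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that the classical Boussinesq system for water waves, which goes back to \textit{[D. H. Peregrine, J. Fluid Mech., 27 (1967), 815--827]}, is not globally well-posed on $\R^2$. For every admissible initial surface, including the flat one, we construct a smooth initial velocity, integrable together with all its derivatives, for which the solution blows up in finite time. The depth stays positive until that time. This answers a question of Klein and Saut, and it contrasts with the one-dimensional global existence theorem of Schonbek and Amick. The singularity is a curved solitary wave which accelerates and reaches infinity in finite time. The dispersion acts as an inviscid Voigt term in just one of the two equations, as in a recent analysis of the elastic-viscous-plastic sea-ice model, and we use this structure to show that the velocity feels the concentration of the depth only logarithmically.
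\end{abstract}

\noindent\textbf{Mathematics Subject Classification:} 35B44 (primary), 35Q35, 35C08, 35J92, 76B15, 76B25 (secondary)

\section{Introduction}
\subsection{Formulation of the classical Boussinesq system}

Boussinesq systems describe long waves of small amplitude on the surface of shallow water. One of the most widely used is the classical Boussinesq system, also called the Peregrine or Amick--Schonbek system:
\begin{subequations}\label{sys}
\begin{gather}
\partial_t\eta+\nabla\cdot\big((1+\eta)u\big)=0,\label{sys1}\\
\partial_t(u-\Delta u)+\nabla\eta+\tfrac12\nabla|u|^2=0,\label{sys2}\\
\eta|_{t=0}=\eta_0,\qquad u|_{t=0}=u_0 .
\end{gather}
\end{subequations}
Here $x\in\R^2$, the scalar $\eta$ is the surface elevation, $1+\eta$ is the depth, and $u\in\R^2$ is the horizontal velocity. This is the member $a=b=c=0$, $d>0$ of the $abcd$ family \cite{BCS1}. The nonlinearity and shallowness parameters have been removed by rescaling $(\eta,u)$ and $(x,t)$, so our results hold for all their positive values.

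We write $W^{\infty,1}=\bigcap_mW^{m,1}(\R^2)$, which is contained in $H^\infty=\bigcap_mH^m(\R^2)$. We call the data \emph{admissible} if $\eta_0,u_0\in W^{\infty,1}$ and the non-cavitation condition $1+\eta_0>0$ holds.

In one space dimension, smooth non-cavitating data of any size give global solutions \cite{Sch,Am,MTZ}. Klein and Saut \cite{KS} state as an open question whether such data can lead to finite-time blow-up in two dimensions. On the basis of simulations, they conjecture that localised smooth non-cavitating data give global solutions \cite[Conjecture 1.3]{KS}. The goal of this paper is to prove that blow-up does occur.

\subsection{The failure of the entropy estimate in two dimensions}\label{sec:formal}

Smooth solutions of \eqref{sys} satisfy
\begin{equation}\label{entropy}
\frac{\rm d}{{\rm d}t}\int\Big[(1+\eta)\log(1+\eta)-\eta+\tfrac12|u|^2+\tfrac12|\nabla u|^2\Big]\dd x=\frac12\int|u|^2\,\nabla\cdot u\dd x .
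\end{equation}
The right-hand side vanishes in one dimension, but not in two. We explain formally why this matters. If $u=-\nabla v$ is very large and $\eta$ is neglected, then \eqref{sys2} reduces to the \emph{intermediate equation}
\begin{equation}\label{inter}
\cN(v):=(1-\Delta)\partial_tv-\tfrac12|\nabla v|^2=0 .
\end{equation}
It has line solitary waves $-\nabla v=c\,Q(n\cdot x-ct)\,n$ of any speed $c>0$ and unit direction $n$, where
\begin{equation}\label{Q}
Q(\xi)=3\operatorname{sech}^2(\xi/2),\qquad Q-Q''=\tfrac12Q^2 .
\end{equation}
Suppose that the crest is slowly curved and reaches the point $x$ at time $\phi(x)$. We will see in Lemma \ref{lem:expansion} that, to leading order,
\begin{equation}\label{plap}
\nabla\cdot\big(|\nabla\phi|^5\nabla\phi\big)=0 .
\end{equation}
Thus the amplitude $c=|\nabla\phi|^{-1}$ \emph{grows} when the rays diverge. In a sector, equation \eqref{plap} has solutions $\phi=-r^{-\beta}b(\theta)$, and the corresponding crest reaches infinity at time $0$.

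Two obstacles separate this picture from a proof. First, \eqref{plap} is elliptic, which reflects a transverse instability of the wave. Second, the maximum of $Q$ exceeds $1$, so the wave sweeps up water and the depth can concentrate exponentially fast in the distance travelled.

\subsection{The main result of this paper}

\begin{theorem}\label{thm:main}
Let $\beta\ge20$, and let $\eta_0\in W^{\infty,1}$ satisfy $1+\eta_0>0$. For every sufficiently small $T>0$ there is $u_0\in W^{\infty,1}$ such that the smooth solution of \eqref{sys} has maximal interval of existence $[0,T)$, on which $1+\eta>0$. Moreover, there are points $X(t)$, with $|X(t)|$ comparable to $(T-t)^{-1/\beta}$, such that
\begin{equation}\label{rate}
\int_{|x-X(t)|<1}|u(x,t)|\dd x\ge C^{-1}(T-t)^{-1-1/\beta}\qquad(0\le t<T).
\end{equation}
In particular, $\|u(t)\|_{L^p}\to\infty$ as $t\uparrow T$ for every $p\in[1,\infty]$. The vorticity, which does not depend on time, satisfies $\|\operatorname{curl}u_0\|_{W^{m,1}}\le C_mT^{1/\beta}$ for all $m$.
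\end{theorem}

Along the way we prove that the growth of the velocity in $L^2$ is the only possible cause of breakdown.

\begin{theorem}\label{thm:cont}
Let $(\eta,u)$ be a smooth solution of \eqref{sys} on $[0,T)$, $T<\infty$, with admissible data, and suppose that $M=\int_0^T\|u\|_{L^2}^2\dd t<\infty$. For each integer $s\ge2$, the norm $\|\eta\|_{H^s}+\|u\|_{H^{s+1}}$ is bounded on $[0,T)$ in terms of $s$, $T$, $M$ and $\|(\eta_0,u_0)\|_{W^{s+3,1}}$. Hence the solution extends beyond $T$.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{thm:main} answers the question in \cite{KS}. It also disproves the global existence part of their conjecture, with `localised' understood as integrability of all derivatives. We do not claim that $u_0$ is compactly supported, small, or exactly curl-free; see Section \ref{sec:concl}.
\item Our treatment of the depth comes from Boutros, Liu, Thomas and Titi \cite{BLTT}. For a two-dimensional sea-ice model, they showed that an inviscid Voigt term in only one of two coupled equations brings the coupling to the borderline of the Sobolev embedding. The Br\'ezis--Gallou\"et--Wainger inequality and a logarithmic Gr\"onwall argument then close the estimates. In \eqref{sys} the Voigt term $-\Delta\partial_tu$ is already part of the model. Their mechanism gives Theorem \ref{thm:cont}. More importantly, it turns an exponentially large bound on $\|\eta\|_{L^\infty}$ into a polynomial loss whose degree does not depend on $\beta$. This removes the second obstacle in Section \ref{sec:formal}.
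\item We remove the first obstacle by regarding the initial velocity along the future path of the wave as a control.
\end{enumerate}
\end{remark}

\subsection{Overview of the literature}
\subsubsection*{The water-wave modelling literature}
System \eqref{sys} is the flat-bottom case of the model of \cite{Per}, written in the form used in \cite{BCS1,KS}. Its relation to the water-wave equations is established in \cite{BCL}. Describing a curved front by rays and an area--speed relation is Whitham's geometrical shock dynamics \cite{Wh}. It was applied to solitary waves and their transverse instability by Ostrovskii and Shrira \cite{OS}; see also \cite{KP}.

\subsubsection*{The mathematical analysis literature}
In two dimensions, solutions of \eqref{sys} are known to exist up to times of the order of the inverse of the nonlinearity parameter \cite{SWX,Bu}. For the Hamiltonian $abcd$ systems with $a,c<0$, small irrotational data give global solutions \cite{KM}. Singular solutions of a one-dimensional Boussinesq system were observed numerically in \cite{BC}. Bae and Granero-Belinch\'on \cite{BG} proved a conditional blow-up result for one-dimensional systems with $b=d=0$, assuming that the depth stays negative on an interval. None of these works decides the question for \eqref{sys}.

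We borrow several further ideas. Homogeneous $p$-harmonic functions are classical \cite{Ar}. Proving an estimate by compactness and a Liouville theorem follows \cite{Si} and, for solitary waves, \cite{MM}. Lemma \ref{lem:liouville} is a two-dimensional relative of the absence of embedded eigenvalues for the BBM equation \cite{MW,CDM}, and we prove it directly. Combining duality with Kakutani's theorem is standard in control theory \cite{FPZ}.

\smallskip
Section \ref{sec:prelim} contains the logarithmic estimates and the proof of Theorem \ref{thm:cont}. In Section \ref{sec:approx} we build an approximate blow-up solution of \eqref{inter}, and in Section \ref{sec:control} we control the linearisation around it. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Section \ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Constants may depend on $\beta$, on $\eta_0$ and on the number of derivatives taken. They do not depend on the parameters $t_0,t_1,R$ introduced later, unless we say so. We abbreviate $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\langle\xi\rangle=1+|\xi|$.

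Let $G=(1-\Delta)^{-1}$. Its kernel, also denoted by $G$, is positive, has unit mass, and satisfies
\begin{equation}\label{kernel}
G(y)\lesssim\log(e+|y|^{-1}),\qquad\int\big(G(y)+|\nabla G(y)|\big)e^{|y|/2}\dd y<\infty .
\end{equation}
We use the inequalities of \cite{BGal,BW} in the following form.

\begin{lemma}[Br\'ezis--Gallou\"et--Wainger inequalities]\label{lem:bgw}
For $F\in L^1\cap H^2$,
\begin{gather}
\|GF\|_\infty\lesssim\|F\|_1\log(e+\|F\|_\infty)+1,\qquad\|\nabla GF\|_2^2\le\|F\|_1\|GF\|_\infty,\label{bgw1}\\
\|\nabla^2GF\|_\infty\lesssim(1+\|F\|_\infty)\log(e+\|F\|_{H^2}),\qquad\|\nabla GF\|_\infty^2\lesssim\|GF\|_\infty\|F\|_\infty .\label{bgw2}
\end{gather}
\end{lemma}
\begin{proof}
For the first bound, split the convolution at $|y|=(e+\|F\|_\infty)^{-1}$ and use \eqref{kernel}. The second follows from $\|\nabla GF\|_2^2\le\int F\,GF$. For the third, split the singular integral at $|y|=(e+\|F\|_{H^2})^{-2}$ and use $H^2\subset C^{1/2}$. For the last, put $\psi=GF$. The identity $\psi=(\lambda^2-\Delta)^{-1}(\lambda^2\psi-\Delta\psi)$ gives $\|\nabla\psi\|_\infty\lesssim\lambda\|\psi\|_\infty+\lambda^{-1}\|\Delta\psi\|_\infty$ for all $\lambda>0$, and $\|\Delta\psi\|_\infty\le2\|F\|_\infty$.
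\end{proof}

System \eqref{sys} couples a transport equation to the ordinary differential equation $\partial_tu=-\nabla G(\eta+\frac12|u|^2)$, and its local theory is standard (cf. \cite{BCS2,KS}). Data in $H^\infty$ give a unique maximal solution in $H^\infty$. It depends continuously on the data, and it continues while $\|\eta\|_{H^2}+\|u\|_{H^3}$ is bounded. Positivity of $1+\eta$ is preserved along characteristics.

Let admissible data be given at time $t_0$, and consider times with $0\le t-t_0\le T$. Set
\begin{equation}\label{qdef}
q(t)=\int_{t_0}^t\big(\eta+\tfrac12|u|^2\big)\dd s,\qquad\Lambda(t)=\int_{t_0}^t\big(1+T+\|\nabla\cdot u_0\|_\infty+\|Gq\|_\infty\big)\dd s .
\end{equation}
Since $\Delta G=G-1$ and $\eta>-1$, we have
\begin{equation}\label{divu}
u=u_0-\nabla Gq,\qquad\nabla\cdot u=\nabla\cdot u_0+q-Gq,\qquad q\ge-T .
\end{equation}

\begin{lemma}[Bounds on the depth]\label{lem:depth}
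The functions $\eta$, $q$ and $\nabla\cdot u$ belong to $L^1$, and
\begin{gather}
\|\eta(t)\|_1\le\|\eta_0\|_1+\int_{t_0}^t\|\nabla\cdot u\|_1\dd s,\label{etaL1}\\
\log\big(e+\|\eta(t)\|_\infty+\|q(t)\|_\infty\big)\le C_T\Big(\Lambda(t)+\log\big(e+\|\eta_0\|_\infty+\|u_0\|_\infty\big)\Big).\label{etaLinf}
\end{gather}
Moreover, $\eta$ depends continuously in $L^1$ on $u_0\in W^{\infty,1}$, uniformly on compact intervals of existence.
\end{lemma}
\begin{proof}
We have $\partial_t|\eta|+\nabla\cdot(|\eta|u)\le|\nabla\cdot u|\le|\nabla\cdot u_0|+|q|+G|q|$. Testing with $e^{-\epsilon|x|}$, applying Gr\"onwall's inequality and letting $\epsilon\to0$ gives the integrability and \eqref{etaL1}.

By \eqref{divu}, $-\nabla\cdot u\le\Lambda'$. Hence $\|1+\eta\|_\infty\le\|1+\eta_0\|_\infty e^{\Lambda}$. By \eqref{bgw2},
\[
\|q(t)\|_\infty\le\int_{t_0}^t\big(\|\eta\|_\infty+\|u_0\|_\infty^2+C\|Gq\|_\infty\|q\|_\infty\big)\dd s,
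\]
and Gr\"onwall's inequality gives \eqref{etaLinf}.

Finally, let $u_0^j\to u_0$, and denote differences by $\delta$. Then $\delta u\to0$ in $H^\infty$, and
\[
\partial_t\delta\eta+\nabla\cdot(\delta\eta\,u^j)=-\nabla\cdot\delta u-\nabla\cdot(\eta\,\delta u).
\]
Thus $\|\delta\eta\|_1\le o(1)+2\int\|\delta q\|_1$ and $\|\delta q\|_1\le o(1)+\int\|\delta\eta\|_1$, so $\|\delta\eta\|_1\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
We have $\|q\|_1\le M+\int\|\eta\|_1$. Together with \eqref{divu} and \eqref{etaL1}, this bounds $\|q\|_1$. Then \eqref{bgw1} and \eqref{etaLinf} give $\Lambda'\le C(1+\Lambda)$, so $\eta$, $q$ and $u$ are bounded in $L^\infty$.

Let $Z=\|\eta\|_{H^s}+\|u\|_{H^{s+1}}+\|q\|_{H^s}$. The usual product and commutator estimates, followed by \eqref{bgw2}, yield
\[
Z'\le C\big(1+\|\eta\|_\infty+\|u\|_\infty+\|\nabla u\|_\infty\big)Z\le CZ\log(e+Z).
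\]
The logarithmic Gr\"onwall inequality bounds $Z$.
\end{proof}

\section{Approximate blow-up solutions to the intermediate equation \eqref{inter}}\label{sec:approx}

From now on the blow-up time is $t=0$. We consider $t\in[-1,0)$ and put
\[
\rho(t)=|t|^{-1/\beta}\ge1 .
\]
For $k>0$ we will often use
\begin{equation}\label{rhoint}
\int_{-1}^t\rho^{\beta+k}\dd s\le\frac\beta k\rho(t)^k,\qquad\int_t^0\rho^{\beta-k}\dd s=\frac\beta k\rho(t)^{-k}.
\end{equation}

\subsection{The expansion around a curved crest}

For $m\in\R$, let $\cS_m$ consist of the smooth functions $\varphi(\xi)$ with the following property. There is a polynomial $\Pi$ of degree at most $m$ (so $\Pi=0$ if $m<0$) such that, for every $\kappa<1$, the function $\varphi$ and its derivatives are $O(e^{-\kappa\xi})$ as $\xi\to+\infty$, while $\varphi-\Pi$ and its derivatives are $O(e^{\kappa\xi})$ as $\xi\to-\infty$. Then
\[
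\partial_\xi\cS_m\subset\cS_{m-1},\qquad\xi\partial_\xi\cS_m\subset\cS_m,\qquad\cS_m\cS_{m'}\subset\cS_{m+m'}.
\]
The operator $L=1-\partial_\xi^2-Q$ is self-adjoint and Fredholm on $L^2(\R)$, with kernel spanned by $Q'$. If $F\in\cS_m$ and $\int FQ'=0$, then $LU=F$ has a solution in $\cS_m$. To see this, subtract a cutoff of the polynomial $(1-\partial_\xi^2)^{-1}\Pi$, solve in $L^2$, and read off the decay from $U=(1-\partial_\xi^2)^{-1}(QU+F)$. We record that
\[
I:=\int(Q')^2\dd\xi=\frac{24}5,\qquad\int Q^3\dd\xi=12I .
\]

For a smooth function $\phi(x)$ with $\nabla\phi\ne0$, define
\[
c=|\nabla\phi|^{-1},\qquad n=c\nabla\phi,\qquad\ell=\nabla\log c=-c\,\nabla^2\phi\,n,\qquad\xi=c\,(\phi-t).
\]
The region $\xi>0$ lies ahead of the crest, and $\xi<0$ is its wake. Let $\cD_j$ be the span of the products of factors $c\,\partial^\nu\phi$, $|\nu|\ge1$, for which $\sum(|\nu|-1)=j$. Differentiation maps $\cD_j$ into $\cD_{j+1}$. Let $\cY_j^m$ be the span of the products $e(x)\varphi(\xi)$ with $e\in\cD_j$ and $\varphi\in\cS_m$. We call $j$ the order.

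\begin{lemma}\label{lem:expansion}
Let $W_0=\int_\xi^\infty Q$. There are universal expressions $W_j\in\cY_j^{j/2}$ and $E_j\in\cD_j$, $j\ge1$, such that $V_J[\phi]=c\sum_{j=0}^JW_j$ satisfies
\begin{equation}\label{resid}
\cN(V_J[\phi])=c^2\Big(-Q'(\xi)\sum_{j=1}^JE_j+\mathcal R_J\Big),\qquad\mathcal R_J\in\sum_{j=J+1}^{2J+2}\cY_j^{j/2-1},
\end{equation}
for every $J\ge1$. Moreover,
\begin{equation}\label{E1}
E_1=c\,\big(\Delta\phi+5\,n\cdot\nabla^2\phi\,n\big)=c^6\,\nabla\cdot\big(|\nabla\phi|^5\nabla\phi\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $v=c\,W(\xi,x)$, $U=-\partial_\xi W$, and
\[
\mathbb D=n\partial_\xi+\nabla_x+\ell(\xi\partial_\xi+1).
\]
Since $\nabla\xi=n+\xi\ell$ and $\partial_t\xi=-c$, we have $\nabla v=c\,\mathbb DW$ and
\begin{equation}\label{Nv}
c^{-2}\cN(v)=U-(\mathbb D+\ell)\cdot(\mathbb D+\ell)U-\tfrac12|\mathbb DW|^2 .
\end{equation}
The first term of $\mathbb D$ maps $\cY_j^m$ into $\cY_j^{m-1}$, and the others map it into $\cY_{j+1}^m$. So if $W_i\in\cY_i^{i/2}$ for all $i$, the part of $\mathbb DW$ of order $i$ lies in $\cY_i^{(i-1)/2}$. The part of \eqref{Nv} of order $j$ then lies in $\cY_j^{j/2-1}$.

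The part of order $0$ vanishes by \eqref{Q}. For $j\ge1$ it equals $LU_j-F_j$, where $F_j\in\cY_j^{j/2-1}$ depends only on $W_0,\dots,W_{j-1}$. Put $E_j=I^{-1}\int F_jQ'\dd\xi$, solve $LU_j=F_j-E_jQ'$ in $\cY_j^{j/2-1}$, and set $W_j=\int_\xi^\infty U_j$. This proves \eqref{resid}.

At first order, \eqref{Nv} gives
\[
F_1=(\nabla\cdot n)Q'+(n\cdot\ell)\big(2\xi Q''+5Q'-QW_0+\xi Q^2\big).
\]
The integrals of the four terms in the last bracket against $Q'$ are $-I$, $5I$, $-\frac12\int Q^3$ and $-\frac13\int Q^3$. Their sum is $-6I$. Hence $E_1=\nabla\cdot n-6\,n\cdot\ell$. As $\nabla\cdot n=c\Delta\phi+n\cdot\ell$, this is \eqref{E1}.
\end{proof}

\subsection{The choice of the arrival time}

In polar coordinates, $\phi_0=-r^{-\beta}b(\theta)$ solves \eqref{plap} if
\[
b''=-\frac{5\beta^2(b')^2+\beta(6\beta+5)H}{H+5(b')^2}\;b,\qquad H=\beta^2b^2+(b')^2 .
\]
The quotient lies between $\beta^2$ and $\beta(6\beta+5)$. The solution with $b(0)=1$ and $b'(0)=0$ is therefore global, even and real analytic, and $H>0$ everywhere. By Sturm comparison it has a first positive zero $\theta_0\le\pi/(2\beta)$, which is simple. Fix a small $\vartheta>0$ such that $b<0$ on $(\theta_0,\theta_0+3\vartheta]$, and fix an integer $J\ge4\beta+10$.

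We take $\phi=\phi_0+\sum_{k=1}^{J-1}r^{-\beta-k}b_k(\theta)$. For large $r$, each element of $\cD_j$ then has an expansion in homogeneous functions of degrees $-j,-j-1,\dots$. In $\sum_{j\le J}E_j$, the term of degree $-1$ vanishes by \eqref{E1}. The term of degree $-1-k$ is the sum of an expression in $b,b_1,\dots,b_{k-1}$ and of the linearisation of $E_1$ at $\phi_0$ applied to $r^{-\beta-k}b_k$. By \eqref{E1}, the latter is a second-order ordinary differential operator in $b_k$ whose leading coefficient never vanishes.

We impose no boundary conditions, so we can solve successively for $b_1,\dots,b_{J-1}$ on $|\theta|\le\theta_0+3\vartheta$ to make these terms vanish. Thus, for $r_0$ large, in the sector
\[
\Sigma=\{r>r_0,\ |\theta|<\theta_0+3\vartheta\}
\]
we have $c\asymp r^{\beta+1}$, $|e|\lesssim r^{-j}$ for $e\in\cD_j$, and
\begin{equation}\label{Esmall}
\Big|\sum_{j\le J}E_j\Big|\lesssim r^{-J-1},\qquad|E_1+E_2|\lesssim r^{-3}.
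\end{equation}
Since $\xi=c\phi+c|t|$, $|c\phi|\lesssim r$ and $c|t|\asymp r(r/\rho)^\beta$, we also have
\begin{equation}\label{xi}
\xi\ge-Cr\ \text{ in }\Sigma,\qquad\xi\ge r\ \text{ if }r\ge C\rho(t),\qquad\xi\gtrsim r\ \text{ if }|\theta|\ge\theta_0+\vartheta/2 .
\end{equation}

Let $0\le\chi\le1$ be smooth with bounded derivatives, supported in $\Sigma$, and equal to $1$ where $r\ge2r_0$ and $|\theta|\le\theta_0+2\vartheta$. Our approximate solution is
\[
V=\chi\,V_J[\phi]\qquad\text{on }\R^2\times[-1,0).
\]

\subsection{Estimates on the approximate solution}

Put $\sigma(\xi)=\min\{1,e^{-\xi/2}\}$.

\begin{lemma}\label{lem:V}
The function $V(t)$ is a Schwartz function, uniformly on compact time intervals. In $\Sigma$ we have $|V|\lesssim c\,\sigma(\xi)$ and
\begin{equation}\label{V1}
|\nabla^mV|\lesssim c\,\big(e^{-|\xi|/2}+r^{-1}\mathbf 1_{\xi<0}\big)\qquad(m\ge1).
\end{equation}
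In the interior of $\{\chi=1\}$,
\begin{equation}\label{V2}
|\nabla V+c\,Q(\xi)n|\lesssim c/r,\qquad|\nabla(V-V_2[\phi])|\lesssim c\,r^{-3}\langle\xi\rangle .
\end{equation}
Finally,
\begin{gather}
\sup_x\int_{-1}^0\big(|\nabla V|+|\nabla^2V|\big)\dd t\lesssim1,\label{V3}\\
\|V(t)\|_{W^{2,\infty}}\lesssim\rho^{\beta+1},\qquad\|\Delta V(t)\|_1\lesssim\rho^{\beta+3},\qquad\|\cN(V)(t)\|_1\lesssim1 .\label{V4}
\end{gather}
\end{lemma}
\begin{proof}
We have $\nabla^m(cW)=c\,\mathbb D^mW$. For $m\ge1$, its part of order $i$ lies in $c\,\cY_i^{(i-1)/2}$. The part of order $0$ decays on both sides of the crest. For $i\ge1$, an element of $\cY_i^{(i-1)/2}$ is $O(r^{-i}e^{-\xi/2})$ when $\xi\ge0$. When $-Cr\le\xi<0$ it is $O(r^{-i}\langle\xi\rangle^{(i-1)/2})$, which is $O(r^{-1})$, and is $O(r^{-3}\langle\xi\rangle)$ if $i\ge3$. The bound on $|V|$ is obtained in the same way.

Where $\nabla\chi\ne0$, either $r$ and $\xi$ are bounded or $\xi\gtrsim r$. So the cutoff does not affect these bounds, and \eqref{V1} and \eqref{V2} follow. Integrating \eqref{V1} with $c\dd t=-{\rm d}\xi$ gives \eqref{V3}. The Schwartz property and the first two bounds in \eqref{V4} follow from \eqref{V1} and \eqref{xi}.

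By \eqref{resid} and \eqref{Esmall}, $|\cN(V_J[\phi])|\lesssim c^2r^{-J/2}\lesssim r^{-3}$. The cutoff adds terms which are bounded and decay exponentially in $r$. This gives the last bound.
\end{proof}

\section{Control of the linearised intermediate equation}\label{sec:control}

Let $-1\le t_0<t_1<0$. For a vector field $a\in L^1(\R^2)$ and a scalar $f\in L^1(\R^2\times(t_0,t_1))$, let $w=S(a,f)\in C([t_0,t_1];L^1)$ be the solution of
\begin{equation}\label{lin}
\partial_tw=\nabla G(\nabla V\cdot w+f),\qquad w(t_0)=a .
\end{equation}
This is a linear ordinary differential equation in $L^1$. We measure $w$ in the weighted space $Y$ with norm
\[
\|w\|_Y=\int_{t_0}^{t_1}\rho^{\beta-5}\|w\|_1\dd t .
\]
Gr\"onwall's inequality only bounds $w$ by $e^{C\rho}$. The aim of this section is to show that the exponential growth can be avoided by a suitable choice of $a$.

\begin{proposition}\label{prop:control}
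There are $\bar t<0$ and constants $C_Y$, $C_m$ $(m\ge0)$ with the following property. If $\bar t\le t_0<t_1<0$, there is a ball $\mathcal O\subset\R^2$, depending on $t_0$ and $t_1$, such that for every $f$ there exists $a\in C_c^\infty(\mathcal O)$ with
\[
\|a\|_{W^{m,1}}\le C_m\rho(t_0)^4\|f\|_{L^1_{x,t}}\quad(m\ge0),\qquad\|S(a,f)\|_Y\le C_Y\|f\|_{L^1_{x,t}} .
\]
\end{proposition}

We argue by duality. Given a bounded vector field $g$, let $p$ solve the linear equation in $L^\infty$
\begin{equation}\label{adj}
p(t)=\int_t^{t_1}(\zeta\nabla V+g)\dd s,\qquad\zeta=-G\,\nabla\cdot p .
\end{equation}
Differentiating $\int p\cdot w$ in time gives
\begin{equation}\label{dual}
\iint g\cdot S(a,f)\dd x\dd t=\iint\zeta f\dd x\dd t+\int p(t_0)\cdot a\dd x .
\end{equation}
To estimate $p$ we need two tools. A Liouville theorem describes $p$ at unit scale, and a family of test functions describes it at the scale of the crest.

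\subsection{A Liouville theorem for the line solitary wave}

\begin{lemma}\label{lem:liouville}
Let $P,\zeta$ be continuous functions of $(\xi,y,\tau)\in\R^3$ with $|P|+|\zeta|\lesssim e^{-\gamma|\xi|}$ for some $\gamma\in(0,1)$. Suppose that, in the sense of distributions,
\[
(\partial_\tau-\partial_\xi)P=Q\zeta,\qquad(1-\partial_\xi^2-\partial_y^2)\zeta=-\partial_\xi P .
\]
Then $(P,\zeta)$ is a constant multiple of $(-\frac12Q^2,Q')$.
\end{lemma}
\begin{proof}
Let $L^2_*$ and $H^1_*$ be the spaces on $\R$ with weight $e^{\gamma|\xi|/2}$. For $(\omega,k)\in\R^2$ put $\mu=\sqrt{1+k^2}$, and define $\mathcal A(\omega,k):H^1_*\times H^2\to L^2_*\times L^2$ by
\[
\mathcal A(\omega,k)(P,\zeta)=\big(i\omega P-P'-Q\zeta,\ \mu^2\zeta-\zeta''+P'\big).
\]

\noindent\textbf{The kernel.} Let $(P,\zeta)\ne0$ lie in the kernel. Then $\zeta\ne0$ and
\begin{equation}\label{ode}
(\partial_\xi-i\omega)(\mu^2-\partial_\xi^2)\zeta=(Q\zeta)' .
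\end{equation}
In the variable $s=e^\xi$ we have $Q=12s/(1+s)^2$, so \eqref{ode} is Fuchsian with singular points $0$, $-1$ and $\infty$. At $0$ and $\infty$, its solutions behave like $s^{\pm\mu}$ and $s^{i\omega}$. Since $\zeta\in L^2$,
\[
\zeta=s^\mu F(s)=s^{-\mu}\widetilde F(s),
\]
where $F$ is holomorphic near $0$ and $\widetilde F$ is holomorphic near $\infty$. The function $F$ continues to $\mathbb C\setminus(-\infty,-1]$, and it equals $s^{-2\mu}\widetilde F$ for $|s|>1$. Its boundary values on the two sides of $(-\infty,-1)$ therefore differ by the factor $e^{4\pi i\mu}$. So $e^{4\pi i\mu}$ or its inverse is an eigenvalue of the monodromy at $s=-1$.

Near that point $Q=-12(\xi-i\pi)^{-2}+O(1)$, and the indicial equation is $\nu(\nu-1)(\nu-2)=12(\nu-2)$. Its roots $-3$, $2$ and $4$ are integers, so the monodromy is unipotent and $2\mu\in\mathbb Z$. Consequently $F$ is single-valued, has a pole of order at most $3$ at $-1$, and is $O(|s|^{-2\mu})$ at infinity. Thus $(1+s)^3F$ is a nonzero polynomial of degree at most $3-2\mu$, and $\mu\in\{1,\frac32\}$.

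If $\mu=\frac32$, then $\zeta$ is a multiple of $\operatorname{sech}^3(\xi/2)$, and $-P'=\mu^2\zeta-\zeta''=Q\zeta$ has nonzero integral. This is impossible, because $P$ decays at both ends.

If $\mu=1$, then $\zeta=\lambda_1Q+\lambda_2Q'$ and $-P'=\frac12\lambda_1Q^2+\lambda_2QQ'$. For the same reason $\lambda_1=0$, so $P=-\frac12\lambda_2Q^2$. Then $i\omega P=P'+Q\zeta=0$. Hence the kernel is trivial unless $(\omega,k)=(0,0)$, where it is spanned by $(-\frac12Q^2,Q')$.

\smallskip
\noindent\textbf{Conclusion.} Integrating from $\pm\infty$ shows that $i\omega-\partial_\xi:H^1_*\to L^2_*$ is bounded below. The map $\zeta\mapsto Q\zeta$ is compact from $H^2$ to $L^2_*$. So $\mathcal A$ is a compact perturbation of an operator which is bounded below, and it is itself bounded below wherever it is injective. For $(\omega,k)\ne(0,0)$ it thus has the smooth left inverse $(\mathcal A^*\mathcal A)^{-1}\mathcal A^*$.

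Let $Z$ be a mollification in $(\tau,y)$ of the given solution. By the equations, $Z$ is a bounded function of $(\tau,y)$ with values in $H^1_*\times H^2$, and its Fourier transform satisfies $\mathcal A\widehat Z=0$. So $\widehat Z$ is supported at the origin. Being bounded, $Z$ is constant, and it lies in the kernel of $\mathcal A(0,0)$.
\end{proof}

\subsection{Test functions}

Let $c_0$ and $n_0$ be the functions $c$ and $n$ associated with $\phi_0$. Define
\[
\cP\alpha=c_0\frac{\rm d}{{\rm d}s}\Big|_{s=0}E_1[\phi_0+s\,c_0^{-2}\alpha].
\]
By \eqref{E1}, this is an elliptic operator with principal part $\Delta+5\,n_0\otimes n_0:\nabla^2$. Its coefficients are real analytic, and it is homogeneous of degree $-2$ under dilations. Put
\[
\Omega_R=\{R/2<r<2R,\ |\theta|<\theta_0+\vartheta\},\qquad\|\alpha\|_{(R)}=\sum_{m=0}^3R^{m-3}\|\nabla^m\alpha\|_1,
\]
and let $\mathcal Lz=(1-\Delta)\partial_tz-\nabla V\cdot\nabla z$.

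\begin{lemma}\label{lem:test}
There are constants $K_m\ge m!$ with the following property. For large $R$ and $\alpha\in C_c^\infty(\Omega_R)$, there are a smooth function $z(x,t)$ and a function $h(x)\ge0$, both supported in the unit neighbourhood of $\Omega_R$, such that for $t\in[-1,0)$
\begin{gather}
\|\nabla z(t)\|_{W^{m,1}}\le K_m\rho(t)^4\|\alpha\|_{(R)}\qquad(m\ge0),\label{test1}\\
|\mathcal Lz+c\,Q'(\xi)\cP\alpha|\le c\,\langle\xi\rangle^2\sigma(\xi)\,h,\qquad\|h\|_1\lesssim\|\alpha\|_{(R)} .\label{test2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\alpha_*$ be the convolution of $\alpha$ with a fixed mollifier supported in the unit ball. Put $[\alpha_*]_k=\sum_{m\le k}r^{m-k}|\nabla^m\alpha_*|$. For $k\ge3$,
\begin{equation}\label{moll}
\|[\alpha_*]_k\|_1+\|\cP(\alpha_*-\alpha)\|_1\lesssim\|\alpha\|_{(R)} .
\end{equation}
Let a dot denote the derivative at $s=0$ along $\phi+s\,c^{-2}\alpha_*$, and let $z$ be this derivative of $V_2[\,\cdot\,]$. The definitions give
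\[
|\dot c|\lesssim[\alpha_*]_1,\qquad c\,\dot\xi=\alpha_*+\xi\dot c,\qquad|c\,\dot e|\lesssim[\alpha_*]_{j+1}\quad(e\in\cD_j).
\]
Since the coefficients built from $\phi$ and from $\phi_0$ differ by a relative error $O(1/r)$, we also have $c\,\dot E_1=\cP\alpha_*+O([\alpha_*]_3)$.

The function $z$ is a sum of terms $\dot c\,e\varphi+c\,\dot e\,\varphi+e\varphi'(\alpha_*+\xi\dot c)$, with $e\in\cD_j$, $j\le2$ and $\varphi\in\cS_1$. Hence
\begin{equation}\label{zbound}
|\nabla^mz|\lesssim\langle\xi\rangle\sigma(\xi)\sum_{i\le m+3}|\nabla^i\alpha_*| .
\end{equation}
The sum has $L^1$ norm $O(\|\alpha\|_1)=O(R^3\|\alpha\|_{(R)})$. By \eqref{xi}, the factor $\langle\xi\rangle\sigma(\xi)$ is $O(R)$ if $R\le4C\rho$, and it is exponentially small in $R$ otherwise. This proves \eqref{test1}.

Next, $\mathcal Lz$ is the derivative of \eqref{resid} with $J=2$, minus $\nabla(V-V_2[\phi])\cdot\nabla z$. The remainder $\mathcal R_2$ has orders $3$ to $6$, with profiles in $\cS_2$, and $|E_1+E_2|\lesssim r^{-3}$. The rules above, together with \eqref{V2} and \eqref{zbound}, therefore give
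\[
|\mathcal Lz+c\,Q'\,\cP\alpha_*|\lesssim c\,\langle\xi\rangle^2\sigma(\xi)\sum_{k=3}^7[\alpha_*]_k .
\]
Now \eqref{test2} follows from \eqref{moll}.
\end{proof}

\subsection{Uniform-in-$(t_0,t_1)$ estimate for the adjoint equation}

Let $\cB$ be the convex symmetric set of vector fields $a$ with $\|a\|_{W^{m,1}}\le K_m$ for all $m$. Set
\[
|p(t_0)|_\cB=\sup_{a\in\cB}\Big|\int p(t_0)\cdot a\dd x\Big|,\qquad\|g\|_*=\int_{t_0}^{t_1}\rho^4\|g\|_\infty\dd t .
\]

\begin{proposition}\label{prop:obs}
There is $\bar t<0$ such that, for $\bar t\le t_0<t_1<0$, every solution of \eqref{adj} satisfies
\[
\|p\|_{L^\infty_{x,t}}\lesssim\rho(t_0)^4|p(t_0)|_\cB+\|g\|_* .
\]
\end{proposition}
\begin{proof}
Otherwise there is a sequence of solutions, indexed by $j$, such that
\begin{equation}\label{contra}
t_0\to0,\qquad\|p\|_{L^\infty_{x,t}}=1,\qquad\rho(t_0)^4|p(t_0)|_\cB+\|g\|_*\le\epsilon:=1/j .
\end{equation}
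We mostly omit the index $j$, and we pass to subsequences freely. Note that $|\zeta|\lesssim1$.

\smallskip
\noindent\textbf{Decay in the wake.} Let $\xi_-=\chi\max\{-\xi,0\}$, extended by zero outside $\Sigma$. By \eqref{xi} and $\nabla\xi=n+\xi\ell$, this function is Lipschitz in $x$, uniformly in $t$. Fix $\gamma\in(0,\frac12]$ such that $\gamma\xi_-$ is $\frac14$-Lipschitz, and put
\[
B=e^{-\gamma\xi_-}+\epsilon\rho(t)^{-4}.
\]
This function is nonincreasing in $t$. We claim that
\begin{equation}\label{wake}
|p|+|\zeta|\lesssim B .
\end{equation}
By \eqref{xi}, there is a constant $\Gamma$ such that $\xi<0$ implies $r^\beta|t|\le\Gamma$. Insert \eqref{V1} into \eqref{adj}, using $|\zeta|\lesssim1$ in the term containing $e^{-|\xi|/2}$. This gives
\[
|p(x,t)|\lesssim B(x,t)+\int_t^{t_1}r^\beta\mathbf 1_{r^\beta|s|\le\Gamma}\,|\zeta(x,s)|\dd s .
\]
Let $M=\exp(K\min\{r^\beta|t|,\Gamma\})$, where $K$ is to be chosen, and let $N$ be the essential supremum of $|p|/(BM)$, which is finite. We have $|\nabla\log M|\lesssim K/\rho(t_0)$, so $\log(BM)$ is $\frac12$-Lipschitz for large $j$. Then \eqref{kernel} gives $|\zeta|\le CNBM$, with $C$ independent of $K$. Moreover,
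\[
\int_t^0r^\beta\mathbf 1_{r^\beta|s|\le\Gamma}\,M\dd s\le M(x,t)/K .
\]
Hence $N\le C+CN/K$. Taking $K=2C$ proves \eqref{wake}.

\smallskip
\noindent\textbf{Decay ahead of the crest.} Let $\tilde p=\int_t^{t_1}\zeta\nabla V\dd s$, so that $|p-\tilde p|\le\epsilon$. Since $\nabla G\in L^1$, the functions $\zeta$ have a common modulus of continuity in $x$. By \eqref{V3}, so do the functions $\tilde p$.

Because $K_m\ge m!$, every Gaussian vector field has a nonzero multiple in $\cB$, and $\cB$ is invariant under translations. Thus the convolution of $p(t_0)$ with any fixed Gaussian tends to zero uniformly. By equicontinuity, $\|\tilde p(t_0)\|_\infty\to0$.

We now use $\tilde p(t)=\tilde p(t_0)-\int_{t_0}^t\zeta\nabla V\dd s$ and \eqref{V1} where $\xi\ge0$, and \eqref{wake} where $\xi<0$. This yields, uniformly,
\begin{equation}\label{loc}
|\tilde p|\le Ce^{-\gamma|\xi|}+o(1)\qquad\text{in }\Sigma\cap\{r\ge2r_0\}.
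\end{equation}
Also $\tilde p=0$ outside $\Sigma$, and $|\tilde p|\lesssim r^{\beta+1}|t_0|$. Choose points $(x_j,s_j)$ at which $|\tilde p|\ge\frac12$. Then $R_j:=|x_j|\to\infty$, and $\xi(x_j,s_j)$ is bounded. Since $c\phi\le\xi$, the points $\hat x_j=x_j/R_j$ converge to a point with $|\theta|\le\theta_0$, which lies in $\Omega_1$.

\smallskip
\noindent\textbf{The limit at unit scale.} Outside $[t_0,t_1]$, extend $\zeta$ by zero and $\tilde p$ as a constant in time. Then, for all $t$,
\[
\partial_t\tilde p=-\zeta\nabla V,\qquad\zeta=-G\,\nabla\cdot\tilde p+o(1),
\]
and \eqref{loc} remains valid. Introduce the coordinates
\[
x=x_j+y_1n(x_j)+y_2n(x_j)^\perp,\qquad t=\phi(x_j)+\tau/c(x_j),
\]
and write vectors in the same frame. Locally uniformly in $(y,\tau)$, we have $\xi\to y_1-\tau$. By \eqref{V2}, $\nabla V/c(x_j)+Q(y_1-\tau)(1,0)\to0$ at the times in $[t_0,t_1]$.

By the Arzel\`a--Ascoli theorem, $\tilde p$ converges locally uniformly to a nonzero field $p_\infty$, and $\zeta$ converges locally uniformly to $\zeta_\infty=-G\,\nabla\cdot p_\infty$. Both limits are $O(e^{-\gamma|y_1-\tau|})$, and
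\[
\partial_\tau p_\infty=Q(y_1-\tau)\,\zeta_\infty\,(1,0).
\]
The second component of $p_\infty$ is independent of $\tau$, so it vanishes. Lemma \ref{lem:liouville}, applied in the variables $(y_1-\tau,y_2,\tau)$, gives $\zeta_\infty=A_\infty Q'(y_1-\tau)$ for a constant $A_\infty\ne0$.

For $x\in\Sigma$, define
\[
A_j(x)=I^{-1}\int_{t_0}^{t_1}\zeta\,Q'(\xi)\,c\dd t .
\]
These functions are uniformly bounded. By dominated convergence,
\begin{equation}\label{Alim}
A_j(x_j+y)\to A_\infty\ne0\qquad\text{for every }y\in\R^2 .
\end{equation}

\smallskip
\noindent\textbf{The limit at the scale of the crest.} Let $\alpha\in C_c^\infty(\Omega_R)$ with $R=R_j$, and let $z$ be given by Lemma \ref{lem:test}. Then $\nabla z=S(\nabla z(t_0),\mathcal Lz)$. By \eqref{dual}, \eqref{test1} and \eqref{contra},
\[
\Big|\iint\zeta\,\mathcal Lz\dd x\dd t\Big|\lesssim\|\alpha\|_{(R)} .
\]
On the support of $h$, the inequality $\xi<0$ implies $\rho\gtrsim R$. So \eqref{wake} gives there
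\[
\int_{t_0}^{t_1}|\zeta|\langle\xi\rangle^2\sigma(\xi)\,c\dd t\lesssim1+\int_{-CR}^0\big(e^{\gamma\xi}+R^{-4}\big)\langle\xi\rangle^2\dd\xi\lesssim1 .
\]
With \eqref{test2} we obtain $|\int A_j\,\cP\alpha\dd x|\lesssim\|\alpha\|_{(R)}$. In terms of $\hat A_j(x)=A_j(R_jx)$, this reads
\begin{equation}\label{macro}
\Big|\int\hat A_j\,\cP\varphi\dd x\Big|\lesssim R_j^{-1}\|\varphi\|_{W^{3,1}}\qquad\big(\varphi\in C_c^\infty(\Omega_1)\big).
\end{equation}
Any weak-$*$ limit $\hat A$ of $\hat A_j$ in $L^\infty(\Omega_1)$ thus solves $\cP^*\hat A=0$. Solutions of elliptic equations with analytic coefficients are analytic \cite[Theorem 8.6.1]{Ho}. By \eqref{xi}, $\hat A$ vanishes where $|\theta|>\theta_0+\vartheta/2$. Hence $\hat A_j\overset*\rightharpoonup0$ in $L^\infty(\Omega_1)$.

\smallskip
\noindent\textbf{The contradiction.} Fix $\lambda\ge1$. Let $\psi$ be a cutoff which equals $1$ near the origin and has small support. Let $\mathbb A_j$ be the principal coefficient matrix of $\cP$ at $\hat x_j$, whose eigenvalues are $1$ and $6$. With $y=x-\hat x_j$ and $\delta=\lambda/R_j$, we use \eqref{macro} for
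\[
\varphi_j=\tfrac12\psi(y)\log\big(\delta^2+y\cdot\mathbb A_j^{-1}y\big).
\]
We have $\|\varphi_j\|_{W^{3,1}}\lesssim\delta^{-1}$ and
\[
\cP\varphi_j=\frac{2\delta^2\,\psi(y)}{(\delta^2+y\cdot\mathbb A_j^{-1}y)^2}+\kappa_j,\qquad|\kappa_j|\lesssim|y|^{-1}.
\]
The functions $\kappa_j$ converge almost everywhere and are bounded in $L^{3/2}(\Omega_1)$. They therefore converge in $L^1$, and so $\int\hat A_j\kappa_j\to0$. By \eqref{Alim} and dominated convergence, the integral of the other term against $\hat A_j$ tends to $2\sqrt6\,\pi A_\infty$. Thus \eqref{macro} gives $|A_\infty|\lesssim\lambda^{-1}$ for every $\lambda\ge1$, which contradicts \eqref{Alim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:control}]
We may assume that $\|f\|_{L^1_{x,t}}=1$. By Proposition \ref{prop:obs}, there is $C_*$ such that
\[
\|\zeta\|_{L^\infty_{x,t}}\le C_*\big(\rho(t_0)^4|p(t_0)|_\cB+\|g\|_*\big).
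\]
Put $\lambda=C_*\rho(t_0)^4$. If $g$ lies in the unit ball of the dual of $Y$, then $|g|\le\rho^{\beta-5}$, and $\|g\|_*\le\beta$ by \eqref{rhoint}. Hence \eqref{dual} gives
\[
\inf_{a\in\lambda\cB}\iint g\cdot S(a,f)\dd x\dd t=\iint\zeta f\dd x\dd t-\lambda|p(t_0)|_\cB\le C_*\beta .
\]
By the Hahn--Banach theorem, the convex set $S(\lambda\cB,f)$ meets the open ball of radius $2C_*\beta$ in $Y$. This gives a control $a$ with the required bounds.

It remains to truncate it. Write $a=a'+a''$, where $a'$ is the product of $a$ with a standard cutoff of large radius. Then
\[
S(a',f)=S(a,f)-a''-S(0,\nabla V\cdot a'').
\]
By \eqref{rhoint}, $\|a''\|_Y\lesssim\rho(t_0)^{-5}\|a\|_1\lesssim1$. On $[t_0,t_1]$, the field $\nabla V$ tends to zero uniformly at infinity. So the last term has norm at most $1$ in $Y$ once the radius is large, depending only on $t_0$ and $t_1$. We replace $a$ by $a'$.
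\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We pose the initial data at $t_0=-T$, with $T$ small, and put $\delta=\rho(t_0)^{-5}$. For $a\in W^{\infty,1}$, let $(\eta,u)$ be the maximal solution of \eqref{sys} with data
\[
\eta(t_0)=\eta_0,\qquad u(t_0)=u_0:=-\nabla V(t_0)+a .
\]
By \eqref{sys2}, the difference $w=u+\nabla V$ solves \eqref{lin} with
\begin{equation}\label{fdef}
f=\cN(V)-\eta-\tfrac12|w|^2 .
\end{equation}
In particular,
\begin{equation}\label{Fdef}
w=a+\nabla GF,\qquad F(t)=\int_{t_0}^t(\nabla V\cdot w+f)\dd s=(1-\Delta)\big(V(t)-V(t_0)\big)-q(t),
\end{equation}
with $q$ as in \eqref{qdef}. By Lemma \ref{lem:depth}, $f$, $F$ and $w$ are integrable in $x$.

\smallskip
\noindent\textbf{Choice of the data by a fixed point.} Fix $t_1\in(t_0,0)$, and let
\[
\Phi(t)=\int_{t_0}^t\big(1+\|\cN(V)\|_1+\|\eta\|_1+\|w\|_2^2\big)\dd s .
\]
Let $t^*(a)$ be the time at which $\Phi$ reaches $\delta$, or $t_1$ if this comes first. By Theorem \ref{thm:cont}, the solution exists beyond $t^*(a)$. Since $\Phi'\ge1$, continuous dependence and Lemma \ref{lem:depth} show that $t^*(a)$ is continuous in $a$. So is
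\[
f_a=f\,\mathbf 1_{t\le t^*(a)}\in L^1\big(\R^2\times(t_0,t_1)\big),
\]
whose norm is at most $\delta$.

With the notation of Proposition \ref{prop:control}, consider
\begin{gather*}
\mathcal K=\big\{a:\ \operatorname{supp}a\subset\overline{\mathcal O},\ \|a\|_{W^{m,1}}\le C_m\rho(t_0)^{-1}\text{ for all }m\big\},\\
\Psi(a)=\big\{a'\in\mathcal K:\ \|S(a',f_a)\|_Y\le C_Y\delta\big\}.
\end{gather*}
The set $\mathcal K$ is compact and convex in the Fr\'echet space $W^{\infty,1}$. The sets $\Psi(a)$ are convex, and they are nonempty by Proposition \ref{prop:control}. The graph of $\Psi$ is closed. Under these conditions the Kakutani--Fan--Glicksberg theorem \cite{Gl} provides $a\in\Psi(a)$.

For this $a$, uniqueness for \eqref{lin} gives $w=S(a,f_a)$ on $[t_0,t^*]$. By \eqref{V4}, for $t\in[t_0,t^*]$,
\begin{equation}\label{FL1}
\|F(t)\|_1\lesssim\int_{t_0}^t\rho^{\beta+1}\|w\|_1\dd s+\delta\le\rho(t)^6\|S(a,f_a)\|_Y+\delta\lesssim\rho(t)^6 .
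\end{equation}
The following estimates hold on $[t_0,t^*]$.

\smallskip
\noindent\textbf{$L^1$-estimate for the elevation.} We have $\nabla\cdot u=-\Delta V+\nabla\cdot a+GF-F$. So \eqref{V4} and \eqref{FL1} give $\|\nabla\cdot u\|_1\lesssim\rho^{\beta+3}$. By \eqref{etaL1} and \eqref{rhoint},
\begin{equation}\label{etafinal}
\|\eta(t)\|_1\lesssim\rho(t)^3 .
\end{equation}

\smallskip
\noindent\textbf{The logarithmic estimate.} Let $\Lambda$ be as in \eqref{qdef}. Since $\|u_0\|_{W^{1,\infty}}\lesssim\rho(t_0)^{\beta+1}$, the bounds \eqref{etaLinf}, \eqref{V4} and \eqref{Fdef} give
\[
\log(e+\|F\|_\infty)\lesssim\Lambda+\rho .
\]
Then \eqref{bgw1} and \eqref{FL1} imply $\|GF\|_\infty\lesssim\rho^6(\Lambda+\rho)$. As $Gq=V(t)-V(t_0)-GF$, we obtain
\[
\Lambda'\lesssim\rho^{\beta+1}+\rho^6(\Lambda+\rho).
\]
The function $\rho^7$ is integrable on $(-1,0)$, so Gr\"onwall's inequality and \eqref{rhoint} yield $\Lambda\lesssim\rho$. The depth may thus be as large as $e^{C\rho}$, but this costs only one power of $\rho$ in the estimate of $GF$. Indeed, $\|GF\|_\infty\lesssim\rho^7$, and by \eqref{bgw1}
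\begin{equation}\label{wfinal}
\|w(t)\|_2^2\lesssim\|a\|_2^2+\|F\|_1\|GF\|_\infty\lesssim\rho(t)^{13}.
\end{equation}

\smallskip
\noindent\textbf{The stopping time is not reached.} By \eqref{V4}, \eqref{etafinal} and \eqref{wfinal},
\[
\Phi(t^*)\lesssim\int_{t_0}^0\rho^{13}\dd s\lesssim\rho(t_0)^{13-\beta}\le\rho(t_0)^{-2}\delta,
\]
because $\beta\ge20$. The constants do not depend on $t_0$ or $t_1$. If $T$ is small, then $\Phi(t^*)<\delta$, and therefore $t^*=t_1$.

\smallskip
\noindent\textbf{Passing to the limit $t_1\uparrow0$.} Along a sequence $t_1\uparrow0$ we obtain controls which satisfy $\|a\|_{W^{m,1}}\le C_m\rho(t_0)^{-1}$, and solutions which satisfy \eqref{wfinal} on $[t_0,t_1]$. By Theorem \ref{thm:cont}, these solutions are bounded in every $H^s$ on compact subintervals of $[t_0,0)$. By the equations, so are their time derivatives.

A subsequence therefore converges locally, with all derivatives, to an $H^\infty$ solution on $[t_0,0)$. Its data are $(\eta_0,-\nabla V(t_0)+a)$. By Fatou's lemma, $a$ obeys the same bounds and \eqref{wfinal} holds on $[t_0,0)$. In particular, $u_0\in W^{\infty,1}$, and $\operatorname{curl}u_0=\operatorname{curl}a$ satisfies the stated estimate. Taking the curl of \eqref{sys2} shows that the vorticity does not depend on time.

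Finally, let $X(t)$ be a point on the axis $\theta=0$ with $\phi(X(t))=t$, so that $|X(t)|\asymp\rho(t)$. On the unit ball around it we have $|\xi|\le2$, and hence $|\nabla V|\gtrsim\rho^{\beta+1}$ by \eqref{V2}. By \eqref{wfinal},
\[
\int_{|x-X(t)|<1}|u|\dd x\ge C^{-1}\rho^{\beta+1}-C\rho^{13/2}\gtrsim|t|^{-1-1/\beta}.
\]
After a shift of time this is \eqref{rate}, and it shows that the solution cannot be continued. The proof of Theorem \ref{thm:main} is complete.\qed

\section{Discussion and conclusion}\label{sec:concl}

We have shown that the global existence theorem of Schonbek and Amick does not extend to the plane. The logarithmic estimates adapted from \cite{BLTT} show that the depth cannot cause a breakdown by itself. The cubic term in \eqref{entropy}, on the other hand, can drive a curved solitary wave to infinity in finite time. We end with the limits of this result.

\paragraph{About the vorticity}
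The vorticity of our solutions can be made arbitrarily small, but we have not made it vanish. It is used at one point. Since all vector fields are allowed as controls, the whole of $p(t_0)$ is small, so the function $P$ in Lemma \ref{lem:liouville} decays at both ends. This excludes the neutral mode $\operatorname{sech}^3(\xi/2)\cos(\sqrt5\,y/2)$. With gradient controls, only $\nabla\cdot p(t_0)$ would be small, and a further argument would be needed.

\paragraph{Decay and size of the data}
The control is spread along the whole path of the wave, so the proof does not give compactly supported data. The data are also large and specially prepared, which is consistent with the absence of blow-up in the simulations of \cite{KS}. We make no claim about generic data, radial data or small data. The solutions lie far outside the regime in which \eqref{sys} approximates water waves, so the theorem is a statement about the model and not about the water-wave equations.

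\end{document}
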